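\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Vb}{\overline{V}}

\title{Zeta morphisms determine rank two deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the zeta element of the universal deformation of an odd two dimensional mod $p$ Galois representation stays non-zero in every non-zero quotient of the local representation at $p$. The quotient need not be a module over the deformation ring. It follows that a deformation is determined by its restriction to $p$ together with its localized zeta element. This is a converse to Nakamura's congruences between zeta morphisms. We also deduce, with no large image hypothesis, that the weak Leopoldt conjecture and $\mu=0$ hold for all deformations on at least one branch of each parity. We do not prove $\mu=0$ on every branch.
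\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Localization of zeta morphisms}
Let $\Sigma$ be a finite set of primes containing $p$, and let $\rb:G_{\Q,\Sigma}\to\GL_2(\F)$ be an odd representation. Throughout, we impose the hypotheses of Theorem 1.1 of \cite{Na}:
\begin{itemize}
\item[(1)] $p\geqq 5$.
\item[(2)] $\rb$ is absolutely irreducible on $G_{\Q(\zeta_p)}$.
\item[(3)] $\rb_p:=\rb|_{G_{\Q_p}}$ has only scalar endomorphisms.
\item[(4)] No twist of $\rb_p$ is an extension of $\overline{\varepsilon}^{\,i}$ by $1$ with $i\in\{-1,0,1\}$.
\end{itemize}
Let $(R,\m)$ be the universal deformation ring of $\rb$, let $\rho^u$ be the universal deformation, and set $V:=(\rho^u)^*(1)$ and $\Vb:=V/\m V$. Nakamura \cite{Na} constructed an $R$-linear map
$$\mathbf{z}_{\Sigma,1}:(\rho^u)^*\rightarrow H^1_{\Iw}(\Z[1/\Sigma],V)$$
which interpolates the zeta morphisms of Kato \cite{Ka}. Colmez and Wang \cite{CW} gave another construction. For each sign we fix a basis $\gamma^{\pm}$ of the $(\pm1)$-eigenspace of complex conjugation on $(\rho^u)^*$, and we set $z^{\pm}:=\mathbf{z}_{\Sigma,1}(\gamma^{\pm})$.

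The interpolation property does not say whether $z^{\pm}$ is non-zero modulo $\m$, and the application to the main conjecture in \S5.3 of \cite{Na} takes such a non-vanishing as a hypothesis. Nor does it say how much of the deformation can be recovered from $z^{\pm}$. Our main theorem addresses both questions.

\begin{thm}\label{main}
Let $W$ be a non-zero finite $\cO[G_{\Q_p}]$-module, and let $V\to W$ be a continuous $\cO[G_{\Q_p}]$-linear surjection. Then, for each sign, the image $z^{\pm}_W$ of $z^{\pm}$ in $H^1_{\Iw}(\Q_p,W)$ is non-zero. More precisely, it generates an infinite $\Lambda$-module.
\end{thm}

For $W=\Vb$, this says that the zeta morphism vanishes at no point of $\mathrm{Spec}(R)$. The theorem says more because the kernel of $V\to W$ need not be an $R$-submodule.

For a local $\cO$-algebra homomorphism $x:R\to A$, we write $V_x:=V\otimes_{R,x}A$. We denote by $z^{\pm}_{x,p}$ the image of $z^{\pm}$ in $H^1_{\Iw}(\Q_p,V_x)$.

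\begin{corollary}\label{rigid}
Let $A$ be a complete Noetherian local $\cO$-algebra with finite residue field, and let $x,y:R\to A$ be local $\cO$-algebra homomorphisms. Suppose that, for one sign, some $A[G_{\Q_p}]$-linear map $V_x\to V_y$ sends $z^{\pm}_{x,p}$ to $z^{\pm}_{y,p}$. Then $x=y$.
\end{corollary}

In \S5.2 of \cite{Na}, newforms which are congruent modulo $\varpi^m$ are shown to have congruent zeta morphisms, once the Euler factors at $\Sigma\setminus\{p\}$ are removed. Corollary \ref{rigid} for $A=\cO/\varpi^m$ is a converse, and it needs only the localizations at $p$. We also show that the coefficients of the Coleman series of $z^{\pm}$ span $R$ over the local deformation ring (Corollary \ref{span}).

Our last application is global. By a branch we mean a character $\eta:\mathrm{Gal}(\Q(\zeta_p)/\Q)\to\Z_p^{\times}$.

\begin{thm}\label{global}
Let $\Vb'\subsetneq\Vb$ be a $G_{\Q_p}$-stable subspace, possibly zero. For each sign, there is a branch $\eta$ with $\eta(\sigma_{-1})=\pm1$ which satisfies the following.
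\begin{itemize}
\item[(i)] The image of $z^{\pm}$ in $H^1_{\Iw}(\Z[1/\Sigma],\Vb)^{\eta}$ is non-zero.
\item[(ii)] The module $H^1_{\Iw}(\Z[1/\Sigma],\Vb)^{\eta}$ is free of rank one over $\Lambda^{\eta}/\varpi$, and it injects into $H^1_{\Iw}(\Q_p,\Vb/\Vb')$.
\item[(iii)] The module $H^2_{\Iw}(\Z[1/\Sigma],V)^{\eta}$ is finitely generated over $R$.
\end{itemize}
\end{thm}

Part (i) is the $\mu=0$ hypothesis of \S5.3 of \cite{Na} for the branch $\eta$. By (iii), $H^2_{\Iw}(\Z[1/\Sigma],V_x)^{\eta}$ is finitely generated over $\Z_p$ for every lift $x$ to the integers of a finite extension of $E$, whether geometric or not. This is the $\eta$-part of the weak Leopoldt conjecture and of Conjecture A of Coates--Sujatha \cite{CS}.

The question behind this article is whether (i) holds on \emph{every} branch. That would be a rank two analogue of the theorem of Ferrero--Washington \cite{FW}, and it is closely tied to Greenberg's $\mu=0$ conjecture \cite{Gr}. Our results fall short of it, because we cannot choose $\eta$. Remark \ref{limit} shows where the method stops.

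We now compare with earlier work. Geng and Zhai \cite{GZ} proved $\mu=0$ for a fixed elliptic curve at all but finitely many primes. The use of modular symbols with $p$-power denominators to study $\mu$-invariants is due to Sun and Kim--Sun (see \S1.4 of \cite{HY}). He and Yan \cite{HY} proved the theorem on such symbols which we use, and deduced the vanishing of analytic $\mu$-invariants in weight two for $p=2,3$. For classical forms, the analytic counterpart of Theorem \ref{global} (i) is implicit in their work. Luo and Ramakrishnan \cite{LR} showed that twisted $L$-values determine a newform. Kramer-Miller \cite{KM} detected congruences by twisted $L$-values, without restricting the twists to $p$-power conductor. Theorem \ref{main} and its corollaries use only the $p$-power cyclotomic tower, and they apply to all deformations, including non-classical and infinitesimal ones.

\subsection{Outline of the proof of the main theorem}
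The proof rests on two theorems of other authors. From the theorem of He--Yan we deduce that the path from $\infty$ to $0$ generates the non-Eisenstein completed homology under the mirabolic subgroup of $\GL_2(\Q_p)$. No Hecke operators are needed for this generation, and that is why we can treat quotients of $V$ which are not $R$-modules. Colmez--Wang identify the path with the localized zeta element. The mirabolic subgroup acts through the operators of a $(\varphi,\Gamma)$-module, which are functorial in the local Galois representation. Hence the generation statement passes to every quotient $W$.

For Theorem \ref{global} we add a version of Kolyvagin's argument in characteristic $p$. It uses primes whose Frobenius acts trivially on $\rb$, so the image of $\rb$ may be small. Euler system arguments without a large image hypothesis are also developed in \cite{HR}, and we claim no priority for that feature.

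\subsection{Contents of the article}
In \S2 we prove the generation theorem for completed homology. In \S3 we recall the results of Nakamura and Colmez--Wang. In \S4 we prove Theorem \ref{main} and its corollaries, and in \S5 we prove Theorem \ref{global}.

\subsection*{Notation}
The field $E$ is a finite extension of $\Q_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. The group $G_{\Q,\Sigma}$ is the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$, and $\varepsilon$ is the cyclotomic character. We set $\Gamma:=\mathrm{Gal}(\Q(\zeta_{p^{\infty}})/\Q)$ and $\Lambda:=\cO[[\Gamma]]$, and define $\sigma_a\in\Gamma$ by $\varepsilon(\sigma_a)=a$. Iwasawa cohomology is normalized as in \cite{Na}. We put
$$u(b):=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad u^-(b):=\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad t(a):=\begin{pmatrix}a&0\\0&1\end{pmatrix}.$$
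The mirabolic subgroup is $P:=\{u(b)t(a)\mid b\in\Q_p,\ a\in\Q_p^{\times}\}$.

\section{Completed homology of modular curves}

\subsection{Cusps with $p$-power denominators}
The following is the case $r=1$, $\alpha_1=u_0=1$ of Theorem 1.4 of \cite{HY}. We omit a congruence condition on the numerators which we do not need.

\begin{thm}[He--Yan]\label{HY}
Let $H\subset\SL_2(\Z)$ have finite index, and let $\overline{H}$ be the smallest congruence subgroup containing $H$. Assume that $H$ is normal in $\overline{H}$ with abelian quotient. Assume also that $H$ contains $u(1)$ and the stabilizer in $\overline{H}$ of every cusp. Then, for all large $n$, every $H$-orbit in $\overline{H}\cdot p^{-n}\subset\mathbb{P}^1(\Q)$ contains a fraction $a/p^n$ with $a\in\Z$.
\end{thm}

Let $\mathrm{Div}^0$ be the group of divisors of degree zero on $\mathbb{P}^1(\Q)$. Suppose that a homomorphism $\phi:\mathrm{Div}^0\to\F$ is invariant under $\Gamma_1(M)$. Then
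$$c_{\phi}:\Gamma_1(M)\to\F,\qquad c_{\phi}(g):=\phi((gr)-(r))$$
is a homomorphism, and it does not depend on the cusp $r$.

\begin{lemma}\label{period}
If $\phi((b)-(\infty))=0$ for all $b\in\Z[1/p]$, then $c_{\phi}=0$.
\end{lemma}

\begin{proof}
The group $H:=\mathrm{Ker}(c_{\phi})$ contains every element of $\Gamma_1(M)$ which fixes a cusp, and $\overline{H}\subset\Gamma_1(M)$. So Theorem \ref{HY} applies. For $g\in\overline{H}$ and large $n$, it gives $h\in H$ and $a\in\Z$ with $hg\cdot p^{-n}=a/p^n$. Then
$$c_{\phi}(g)=c_{\phi}(hg)=\phi((a/p^n)-(1/p^n))=0.$$
Thus $H=\overline{H}$. Hence $c_{\phi}$ extends continuously to the closure $\prod_lC_l$ of $\Gamma_1(M)$ in $\prod_l\SL_2(\Z_l)$.

The extension kills $u(1)$ and $u^-(M)$, so it kills $u(\Z_l)$ and $u^-(M\Z_l)$ for every $l$. These two groups generate $C_l$. This is standard if $l\nmid M$. If $l\mid M$, it follows from the Iwahori decomposition and the identity
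$$u(b)u^-(M)=u^-(M/d)\begin{pmatrix}d&0\\0&d^{-1}\end{pmatrix}u(b/d),\qquad d=1+Mb.$$
Therefore $c_{\phi}=0$.
\end{proof}

\subsection{Generation under the mirabolic subgroup}
Let $N\geqq1$ be prime to $p$. Let $K^p\subset\prod_{l\ne p}\GL_2(\Z_l)$ consist of the matrices whose bottom row is congruent to $(0,1)$ modulo $N$. For $r\geqq1$, let $Y_r$ be the complex modular curve of level $K^pK_r$, where $K_r:=1+p^r\mathrm{M}_2(\Z_p)$. We set
$$\widetilde{H}(N):=\varprojlim_rH_1^{BM}(Y_r,\cO),\qquad S(N):=\varinjlim_rH^1_c(Y_r,\F).$$
Then $S(N)$ is the continuous $\F$-linear dual of $\widetilde{H}(N)/\varpi$. In terms of modular symbols,
$$S(N)=\mathrm{Hom}_{\GL_2(\Q)^+}\bigl(\mathrm{Div}^0,\ C^{\infty}(\GL_2(\mathbb{A}_f)/K^p,\F)\bigr).$$
Here $C^{\infty}$ denotes the functions which are right invariant under some $K_r$. Equivariance means $\Phi(gD)(gx)=\Phi(D)(x)$, and $\GL_2(\Q_p)$ acts by right translation.

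The path from $\infty$ to $0$ defines an element $\delta\in\widetilde{H}(N)$, whose pairing with $\Phi\in S(N)$ is
$$\delta(\Phi)=\Phi((0)-(\infty))(1).$$
The rational matrix $t(p)$ preserves this path, and its components away from $p$ lie in $K^p$. Hence
\begin{equation}\label{tp}
t(p)\delta=\delta .
\end{equation}

Let $\n$ be a non-Eisenstein maximal ideal of the Hecke algebra away from $Np$. Then $\widetilde{H}(N)_{\n}$ is a direct summand of $\widetilde{H}(N)$, and we also write $\delta$ for the projection of $\delta$ to it.

\begin{prop}\label{gen}
The $\cO$-span of $P\cdot\delta$ is dense in $\widetilde{H}(N)_{\n}$.
\end{prop}

\begin{proof}
By duality and Nakayama's lemma, it is enough to show that
$$S':=\{\Phi\in S(N)_{\n}\mid\delta(g\Phi)=0\text{ for all }g\in P\}$$
is zero. Suppose that it is not. It is a smooth representation of $P$ in characteristic $p$, so it contains some $\Phi\ne0$ fixed by the pro-$p$ group $u(\Z_p)$. Choose $r$ such that $K_r$ fixes $\Phi$.

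For $a\in\Z_p^{\times}$, put $\phi_a(D):=\Phi(D)(t(a))$. This symbol is invariant under $\Gamma_1(Np^r)$, because $t(a)$ normalizes $u(\Z_p)K_r$. For $b\in\Z[1/p]$, the components of $u(b)$ away from $p$ lie in $K^p$, so
$$\phi_a((b)-(\infty))=\delta(u(-b)t(a)\Phi)=0.$$
Lemma \ref{period} gives $c_{\phi_a}=0$.

Since $\det K^p=\prod_{l\ne p}\Z_l^{\times}$, the elements $t(a)$ represent all the connected components of $Y_r$. On the component of $t(a)$, the image of $\Phi$ in $H^1(Y_r,\F)$ is given by the restriction of $c_{\phi_a}$. So this image is zero. The cohomology of the boundary is Eisenstein, so $H^1_c(Y_r,\F)_{\n}\to H^1(Y_r,\F)_{\n}$ is injective. Hence $\Phi=0$, a contradiction.
\end{proof}

\section{Coleman series of zeta morphisms}

\subsection{Nakamura's classes}
For $l\notin\Sigma$, set $P_l(X):=\det(1-\mathrm{Frob}_lX\mid\rho^u)$, where $\mathrm{Frob}_l$ is a geometric Frobenius. We use the following properties from Theorem 1.1 and \S5.3 of \cite{Na}.
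\begin{itemize}
\item[(Z1)] $\sigma_{-1}z^{\pm}=\pm z^{\pm}$.
\item[(Z2)] For $l\notin\Sigma$, the class $P_l(\sigma_l^{-1})z^{\pm}$ is the corestriction of a class in $H^1_{\Iw}(\Z[1/(\Sigma\cup\{l\}),\zeta_l],V)$.
\item[(Z3)] At the point attached to a newform, $\mathbf{z}_{\Sigma,1}$ specializes to Kato's zeta morphism multiplied by the Euler polynomials at the primes of $\Sigma\setminus\{p\}$.
\item[(Z4)] For $l\notin\Sigma$, the deformation ring for $\Sigma\cup\{l\}$ surjects onto $R$, and $\mathbf{z}_{\Sigma\cup\{l\},1}$ specializes to $P_l(\sigma_l^{-1})\mathbf{z}_{\Sigma,1}$.
\end{itemize}
Under our hypotheses, $R$ is a localized big Hecke algebra (\S2.1.2 of \cite{Na}). In particular, an element of $R$ which vanishes at all the modular points of weight two is zero.

\subsection{The reciprocity law of Colmez--Wang}
Let $\cO_{\mathcal{E}}$ be the $p$-adic completion of $\cO((X))$. Let $D$ be Fontaine's exact functor from finite $\cO[G_{\Q_p}]$-modules to \'etale $(\varphi,\Gamma)$-modules over $\cO_{\mathcal{E}}$. There is a functorial isomorphism
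$$\Col:H^1_{\Iw}(\Q_p,W)\overset{\sim}{\rightarrow}D(W)^{\psi=1}$$
(see \cite{CC}). We set $D(V):=\varprojlim_nD(V/\m^nV)$, which is free of rank two over $\varprojlim_n(R/\m^n)((X))$. The localization of $z^{\pm}$ at $p$ gives an element $\Col(z^{\pm})\in D(V)^{\psi=1}$, which we call its Coleman series.

\begin{thm}[Colmez--Wang]\label{CW}
There are an integer $N$ prime to $p$, a non-Eisenstein maximal ideal $\n$, and continuous $\cO$-linear maps $c^{\pm}:\widetilde{H}(N)_{\n}\to D(V)$ with the following properties.
\begin{itemize}
\item[(i)] For $b\in\Z_p$ and $a\in\Z_p^{\times}$, one has
$$c^{\pm}\circ u(b)=(1+X)^bc^{\pm},\qquad c^{\pm}\circ t(a)=\sigma_a\circ c^{\pm},\qquad c^{\pm}\circ t(p)^{-1}=\psi\circ c^{\pm}.$$
\item[(ii)] For every $n$, the image of $c^{\pm}$ generates $D(V/\m^nV)$ over $\cO_{\mathcal{E}}$.
\item[(iii)] $c^{\pm}(\delta)=\Col(z^{\pm})$.
\end{itemize}
\end{thm}

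\begin{proof}
This restates the factorization theorem and the interpolation theorem in the introduction of \cite{CW}, applied to the family $\rho_T=(\rho^u)^*$. We explain the translation.

Our hypotheses make the residual representation generic in their sense. So their refinement of Emerton's factorization \cite{Em} of completed cohomology holds integrally. In the factor away from $p$, take the vector which is normalized spherical outside $\Sigma$ and has Kirillov function $1_{\Z_l^{\times}}$ at each $l\in\Sigma\setminus\{p\}$. It is fixed by $K^p$ for a suitable $N$. Their Kirillov model is an isometry, so this vector identifies $\rho_T\otimes_R\Pi_p$ with a saturated submodule of completed cohomology. Here $\Pi_p$ is the factor at $p$.

Taking duals and evaluating at $\gamma^{\pm}$, we get $\GL_2(\Q_p)$-equivariant surjections $\widetilde{H}(N)_{\n}\to\Pi_p^*$. We define $c^{\pm}$ by composing them with Colmez's map $\mathrm{Res}_{\Z_p}:\Pi_p^*\to D(V)$. That map satisfies (i). Its image in $D(V/\m^nV)$ contains the lattice $D^{\natural}(V/\m^nV)$, which gives (ii); see Chapter II of \cite{Co}, in particular Corollaire II.2.9.

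At a classical point, their interpolation theorem says that $\delta$, evaluated on the normalized newvectors away from $p$, is the localization of Kato's class. Replacing the newvector at $l$ by $1_{\Z_l^{\times}}$ removes the Euler factor at $l$. By (Z3), the two sides of (iii) therefore agree at the modular points of weight two. Comparing coefficients in a basis of $D(V)$, we see that they agree over $R$.
\end{proof}

\section{Proof of the main theorem}

\subsection{Non-vanishing in local quotients}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a sign, and choose $n$ such that $V\to W$ factors through $V/\m^nV$. Let $c_W:\widetilde{H}(N)_{\n}\to D(W)$ be the composite of $c^{\pm}$ with $D(V)\to D(W)$. The map $D(V/\m^nV)\to D(W)$ is $\cO_{\mathcal{E}}$-linear and surjective, and $D(W)\ne0$. Hence $c_W\ne0$ by Theorem \ref{CW} (ii).

Every $g\in P$ can be written as
$$g=t(p)^{-i}u(b)t(a)t(p)^j\qquad(i\geqq0,\ j\in\Z,\ b\in\Z_p,\ a\in\Z_p^{\times}).$$
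The map $D(V)\to D(W)$ commutes with $X$, $\Gamma$ and $\psi$. So (\ref{tp}) and Theorem \ref{CW} (i), (iii) give
$$c_W(g\delta)=\psi^i\bigl((1+X)^b\sigma_a\Col(z_W^{\pm})\bigr).$$
If $z_W^{\pm}$ were zero, then $c_W$ would vanish on $P\cdot\delta$. By continuity and Proposition \ref{gen}, it would vanish everywhere. Therefore $z^{\pm}_W\ne0$.

Suppose next that $\Lambda z^{\pm}_W$ is finite. Then $z_W^{\pm}$ is fixed by an open subgroup $\Gamma'\subset\Gamma$. By the Chebotarev density theorem, there is a prime $l\notin\Sigma$ with $\sigma_l\in\Gamma'$ and $\rho^u(\mathrm{Frob}_l)\equiv1$ modulo $\m^n$. For this prime, $P_l(X)\equiv(1-X)^2$ modulo $\m^n$.

Regard $W$ as a quotient of the universal representation for $\Sigma\cup\{l\}$, and lift $\gamma^{\pm}$ to a basis of the corresponding eigenspace. By (Z4), the image of the resulting zeta element in $H^1_{\Iw}(\Q_p,W)$ is $(1-\sigma_l^{-1})^2z_W^{\pm}=0$. This contradicts the first part of the proof, applied to $\Sigma\cup\{l\}$.
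\end{proof}

\begin{rem}\label{limit}
To treat a given branch $\eta$, one would need Proposition \ref{gen} for the $\eta$-component of $\delta$. In the proof, the hypothesis of Lemma \ref{period} would then be replaced by the vanishing of a weighted sum over the fractions congruent to $\zeta b$ modulo $\Z_p$, for $\zeta\in\mu_{p-1}$. Theorem \ref{HY} controls only one fraction at a time. The simultaneous version is Conjecture 1.2 of \cite{HY}, which we do not prove.
\end{rem}

\subsection{Recovering a deformation from its zeta element}

\begin{proof}[Proof of Corollary \ref{rigid}]
We may assume that $A$ is finite. Let $\iota:V_x\to V_y$ be the given map, and let $\pi_x:V\to V_x$ and $\pi_y:V\to V_y$ be the specialization maps. Let $W\subset V_y$ be the image of the $\cO[G_{\Q_p}]$-linear map $\iota\circ\pi_x-\pi_y$.

The map $H^1_{\Iw}(\Q_p,W)\to H^1_{\Iw}(\Q_p,V_y)$ is injective, since $D$ is exact. It sends $z_W^{\pm}$ to $\iota(z^{\pm}_{x,p})-z^{\pm}_{y,p}=0$. Theorem \ref{main} therefore forces $W=0$, that is, $\iota\circ\pi_x=\pi_y$. For $r\in R$ and $v\in V$, we obtain
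$$x(r)\pi_y(v)=\iota(\pi_x(rv))=\pi_y(rv)=y(r)\pi_y(v).$$
Taking $v$ to be a member of an $R$-basis of $V$ gives $x(r)=y(r)$.
\end{proof}

Let $R_p$ be the universal deformation ring of $\rb_p$, and let $V_p$ be the Tate dual of its universal deformation. Fix an isomorphism $V\simeq V_p\otimes_{R_p}R$ of representations of $G_{\Q_p}$, and a basis $e_1,e_2$ of $D(V_p)$. Then we can write
$$\Col(z^{\pm})=\sum_{i=1}^2\Bigl(\sum_{n\in\Z}a^{\pm}_{i,n}X^n\Bigr)e_i\qquad(a^{\pm}_{i,n}\in R).$$

\begin{corollary}\label{span}
For each sign, the coefficients $a^{\pm}_{i,n}$ topologically generate $R$ as an $R_p$-module.
\end{corollary}

\begin{proof}
If they do not, some continuous $R_p$-linear surjection $\lambda:R\to\F$ kills all of them. The map $\mathrm{id}\otimes\lambda:V_p\otimes_{R_p}R\to\Vb$ is a $G_{\Q_p}$-equivariant surjection. The induced map $D(V)\to D(\Vb)$ applies $\lambda$ to each coefficient, so it kills $\Col(z^{\pm})$. This contradicts Theorem \ref{main}.
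\end{proof}

\section{An application to Iwasawa cohomology}

\subsection{An Euler system argument in characteristic $p$}
Fix a branch $\eta$, and set $\Omega:=\Lambda^{\eta}/\varpi\simeq\F[[Y]]$. Let $\kappa:G_{\Q,\Sigma}\to\Gamma\to\Omega^{\times}$ be the tautological character, and set
$$T:=\Vb\otimes_{\F}\Omega(\kappa^{-1}),\qquad T^*:=\mathrm{Hom}_{\Omega}(T,\Omega)(1)=\rb\otimes_{\F}\Omega(\kappa).$$
Then $H^i(G_{\Q,\Sigma},T)=H^i_{\Iw}(\Z[1/\Sigma],\Vb)^{\eta}$. A choice of $\zeta_p$ gives a perfect pairing $\langle\ ,\ \rangle:T\times T^*\to\Omega$. Since $\rb$ is absolutely irreducible, $T/YT$ and $T^*/YT^*$ have no non-zero invariants. Hence $H^1(G_{\Q,\Sigma},T)$ and $H^1(G_{\Q,\Sigma},T^*)$ are free $\Omega$-modules.

Take the sign with $\eta(\sigma_{-1})=\pm1$, and let $z:G_{\Q,\Sigma}\to T$ be a cocycle which represents the image of $z^{\pm}$.

\begin{lemma}\label{kol}
Let $y:G_{\Q,\Sigma}\to T^*$ be a cocycle whose class is trivial at every prime of $\Sigma$. Let $l\notin\Sigma$ be a prime with $l\equiv1\bmod p$, and let $\mathrm{Fr}$ be an arithmetic Frobenius at $l$. Assume that $\rb(\mathrm{Fr})=1$, and set $f:=1-\kappa(\mathrm{Fr})^{-1}$. Then
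$$\langle z(\mathrm{Fr}),y(\mathrm{Fr})\rangle\in f\Omega .$$
\end{lemma}

\begin{proof}
We have $f\ne0$, because $\sigma_l$ is a non-trivial element of the pro-$p$ part of $\Gamma$. The element $\mathrm{Fr}-1$ acts on $T$ as $-f$, and $P_l(\sigma_l^{-1})$ has image $f^2$ in $\Omega$.

Choose a surjection $\chi:\mathrm{Gal}(\Q(\zeta_l)/\Q)\to\F_p$. Let $G_{\Q}$ act on $\F[\epsilon]/(\epsilon^2)$ through $1+\epsilon\chi$. By (Z2) and Shapiro's lemma, the class of $f^2z$ lifts to $H^1(G_{\Q,\Sigma\cup\{l\}},T\otimes_{\F}\F[\epsilon]/(\epsilon^2))$. After adding a coboundary, we may represent the lift by a cocycle
$$c=f^2z+\epsilon b .$$
The cocycle condition for $c$ reads
$$b(gh)=b(g)+gb(h)+\chi(g)f^2gz(h).$$
So $b$ modulo $f^2$ is a cocycle with values in $T/f^2T$.

We compute its ramification at $l$. The restriction of $c$ to the inertia group $I_l$ is a continuous homomorphism to $\epsilon T$, which is killed by $p$. Hence it factors through $\chi|_{I_l}$. Choose $\sigma\in I_l$ with $\chi(\sigma)=1$, and lift $\mathrm{Fr}$ to $G_{\Q_l}$. The commutator of $\mathrm{Fr}$ and $\sigma$ lies in $I_l\cap\mathrm{Ker}(\chi)$, so it acts trivially and $c$ vanishes on it. Thus $c(\mathrm{Fr}\,\sigma)=c(\sigma\,\mathrm{Fr})$, which means
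$$(\mathrm{Fr}-1)c(\sigma)=(\sigma-1)c(\mathrm{Fr}).$$
This gives $-fb(\sigma)=f^2z(\mathrm{Fr})$. Since $T$ is torsion free, $b(\sigma)=-fz(\mathrm{Fr})$.

Now apply the global reciprocity law to the cup product of $b$ and $y$ modulo $f^2$. The local invariants at $\Sigma$ vanish by the assumption on $y$, and the invariant at $\infty$ vanishes because $p$ is odd. So the invariant at $l$ is zero in $\Omega/f^2\Omega$. The class $y$ is unramified at $l$. By the description of the pairing between the singular quotient and the unramified subgroup (\S\S1.2--1.3 of \cite{MR}), this invariant is a unit times
$$\langle b(\sigma),y(\mathrm{Fr})\rangle=-f\langle z(\mathrm{Fr}),y(\mathrm{Fr})\rangle .$$
Dividing by $f$ proves the lemma.
\end{proof}

\begin{prop}\label{H2}
If the class of $z$ is non-zero, then $H^2(G_{\Q,\Sigma},T)$ is finite.
\end{prop}

\begin{proof}
Suppose that it is infinite, and set $B:=T^*\otimes_{\Omega}(\mathrm{Frac}(\Omega)/\Omega)$. For each $v\in\Sigma$, some element of $G_{\Q_v}$ acts on $T^*$ by a scalar different from $1$. So $H^0(\Q_v,B)$ is finite, and so is its dual $H^2(\Q_v,T)$. By Poitou--Tate duality, the kernel of
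$$H^1(G_{\Q,\Sigma},B)\to\bigoplus_{v\in\Sigma}H^1(\Q_v,B)$$
is infinite. It is cofinitely generated over $\Omega$, so its $Y$-adic Tate module is non-zero. The Tate module of $H^1(G_{\Q,\Sigma},B)$ is $H^1(G_{\Q,\Sigma},T^*)$. We thus find a non-zero class in the latter group whose localizations at $\Sigma$ are torsion. Multiplying by a power of $Y$, we obtain a cocycle $y$ as in Lemma \ref{kol} whose class is non-zero.

Let $H\subset G_{\Q,\Sigma}$ be the intersection of the kernels of $\rb$ and $\varepsilon$. The restrictions of $z$ and $y$ to $H$ are homomorphisms. By the Chebotarev density theorem, any $h\in H$ can be approximated by Frobenius elements to which Lemma \ref{kol} applies. The corresponding elements $f$ tend to $0$. Hence $\langle z(h),y(h)\rangle=0$ for all $h\in H$, and therefore
\begin{equation}\label{pol}
\langle z(h),y(h')\rangle+\langle z(h'),y(h)\rangle=0\qquad(h,h'\in H).
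\end{equation}

Choose $g\in\mathrm{Ker}(\rb)$ with $\varepsilon(g)\in1+p\Z_p$ and $\varepsilon(g)\ne1$, and set $s:=\kappa(g)$. Then $g$ acts by $s^{-1}$ on $T$ and by $s$ on $T^*$. Replacing $h'$ by $gh'g^{-1}$ in (\ref{pol}) gives
$$s\langle z(h),y(h')\rangle+s^{-1}\langle z(h'),y(h)\rangle=0.$$
Since $s^2\ne1$, the two equations imply $\langle z(H),y(H)\rangle=0$.

The image of $g$ is central in $G_{\Q,\Sigma}/H$. So $s-1$ kills the first cohomology of this group with coefficients in $T$ or $T^*$. The classes of $z$ and $y$ are not torsion, so the inflation-restriction sequence shows that $z(H)\ne0$ and $y(H)\ne0$. The set $z(H)$ is stable under $G_{\Q,\Sigma}$. As $\rb$ is absolutely irreducible, $z(H)$ spans $T\otimes_{\Omega}\mathrm{Frac}(\Omega)$. This contradicts $\langle z(H),y(H)\rangle=0$.
\end{proof}

\subsection{Proof of Theorem \ref{global}}
Apply Theorem \ref{main} to $W=\Vb/\Vb'$. The module $\Lambda z_W^{\pm}$ is infinite, so for some branch $\eta$ the $\eta$-component of $z_W^{\pm}$ is not $\Omega$-torsion. By (Z1), $\eta(\sigma_{-1})=\pm1$. This proves (i).

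Proposition \ref{H2} now shows that $H^2(G_{\Q,\Sigma},T)$ is finite. Since $\rb$ is odd, the global Euler characteristic formula shows that the free module $H^1(G_{\Q,\Sigma},T)$ has rank one. One of its elements has non-torsion image in $H^1_{\Iw}(\Q_p,W)^{\eta}$, so the localization map is injective. This proves (ii).

Finally, $G_{\Q,\Sigma}$ has $p$-cohomological dimension at most two, so $H^2_{\Iw}$ commutes with base change. The compact $R$-module $H^2_{\Iw}(\Z[1/\Sigma],V)^{\eta}$ therefore reduces modulo $\m$ to the finite module $H^2(G_{\Q,\Sigma},T)$. Nakayama's lemma gives (iii). \qed

\end{document}
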